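\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bbm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\Lp}{\textup{L}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\Dic}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Norm-variation of nilpotent double ergodic averages]{Norm-variation of ergodic averages with respect to two transformations generating a nilpotent group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A30; Secondary 42B25, 43A80}

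\begin{abstract}
We prove that the double ergodic averages of two transformations generating a nilpotent group have bounded $2$-variation in the $\Lp^2$ norm. For commuting transformations this is a theorem of Durcik, Kova\v{c}, \v{S}kreb, and Thiele. The result follows from a square function estimate on $\Lp^{p_1}\times\Lp^{p_2}$, valid for all $2<p_1,p_2<\infty$ and along every sequence of times, which gives the optimal norm-variation exponent in that whole range.
\end{abstract}

\maketitle

\section{Introduction}
Ergodic averages converge at no uniform rate, but one can often bound how much they fluctuate on the way to their limit. Let $(X,\mathcal F,\mu)$ be a $\sigma$-finite measure space. For the averages of a function $f\in\Lp^2(X)$ along one measure-preserving transformation, Jones, Ostrovskii, and Rosenblatt~\cite{jor} showed that the norms of the increments along any sequence of times are square summable.

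Two measure-preserving transformations $S,T$ and two functions $f,g$ give rise to the \emph{double ergodic averages}
\begin{equation}\label{eq:av}
M_n(f,g)(x):=\frac1n\sum_{i=0}^{n-1}f(S^ix)\,g(T^ix).
\end{equation}
When $ST=TS$, their norm convergence is due to Conze and Lesigne~\cite{cl}. Under the same assumption Durcik, Kova\v{c}, \v{S}kreb, and Thiele~\cite{dkst} proved that
\begin{equation}\label{eq:dkst}
\sum_{j=1}^m\|M_{n_j}(f,g)-M_{n_{j-1}}(f,g)\|_{\Lp^2(X)}^2\le C\,\|f\|_{\Lp^4(X)}^2\|g\|_{\Lp^4(X)}^2
\end{equation}
for all positive integers $n_0<\cdots<n_m$. Commutativity is not needed for convergence. By a theorem of Bergelson and Leibman~\cite{bl1}, it is enough that $S$ and $T$ generate a nilpotent group. We show that \eqref{eq:dkst} holds in this generality, with no loss in any of the exponents, and we extend it to other Lebesgue spaces.

\begin{theorem}\label{thm:main}
Let $s\ge1$, $2<p_1,p_2<\infty$, and $1/p=1/p_1+1/p_2$. There is a constant $C=C(s,p_1,p_2)$ with the following property. If $S,T$ are invertible measure-preserving transformations of a $\sigma$-finite measure space $X$ and generate a nilpotent group of class at most $s$, then
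\begin{equation}\label{eq:main}
\bigg\|\Big(\sum_{j=1}^m|M_{n_j}(f,g)-M_{n_{j-1}}(f,g)|^2\Big)^{1/2}\bigg\|_{\Lp^p(X)}\le C\,\|f\|_{\Lp^{p_1}(X)}\|g\|_{\Lp^{p_2}(X)}
\end{equation}
for all $f\in\Lp^{p_1}(X)$, $g\in\Lp^{p_2}(X)$, and all positive integers $m$ and $n_0<\cdots<n_m$. In particular, \eqref{eq:dkst} holds with a constant that depends only on $s$.
\end{theorem}

To our knowledge, the quantitative information available in the literature for general nilpotent pairs consists of the metastability bounds of Walsh~\cite{walsh} and Zorin-Kranich~\cite{zk}. The later work on \eqref{eq:dkst} keeps commutativity and increases the number of transformations. Norm-variation estimates hold with any exponent $\varrho>4$ for three commuting transformations, by Durcik, Slav\'ikov\'a, and Thiele~\cite{dst}, and with any $\varrho>2^{d-1}$ for $d$ of them, by van Doorn, Durcik, Roos, Slav\'ikov\'a, and Thiele~\cite{ddrst}.

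Two other lines of recent work are related to ours. The singular integral analogue of \eqref{eq:av} for commuting translations is the triangular Hilbert transform. Its maximal and pointwise $\varrho$-variation estimates on $\Lp^3\times\Lp^3$, $\varrho>2$, were proved in \cite{oa1,oa2}, and Li, Liu, Wang, and Wu~\cite{llww} extended the maximal estimate to $2<p_1,p_2<\infty$. For polynomial averages of a single function on nilpotent groups, there are variation estimates with $\varrho>2$ by Ionescu, Magyar, Mirek, and Szarek~\cite{imms} in step two and by Song~\cite{song} in every step. Note that \eqref{eq:main} is an endpoint statement. From a pointwise variation estimate with $\varrho>2$, or from a jump inequality, one would only obtain it with a constant that grows with $m$.

For a sequence $(a_n)$ in a Banach space $B$, let $\|a_n\|_{\textup V^\varrho(B)}$ be the supremum of the quantities $(\sum_j\|a_{n_j}-a_{n_{j-1}}\|_B^\varrho)^{1/\varrho}$ over all finite increasing sequences of indices.

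\begin{corollary}\label{cor:rho}
Let $s,p_1,p_2,p$ be as in Theorem~\ref{thm:main} and let $1\le\varrho<\infty$. The estimate
\[ \|M_n(f,g)\|_{\textup V^\varrho(\Lp^p(X))}\le C\,\|f\|_{\Lp^{p_1}(X)}\|g\|_{\Lp^{p_2}(X)} \]
holds with a constant independent of $X,S,T,f,g$ if and only if $\varrho\ge\max\{2,p\}$.
\end{corollary}

Already for commuting transformations this enlarges the range of exponents obtained in \cite{dkst}, as was anticipated there on the basis of the model case treated by Kova\v{c}~\cite{kovac}. Passing to nilpotent groups also yields the following weighted estimate, which is of interest even when $S$ and $T$ commute.

\begin{corollary}\label{cor:phase}
Let $P$ be a real polynomial of degree at most $d$. Then \eqref{eq:main} holds for the averages $\frac1n\sum_{i<n}e^{2\pi\mathrm iP(i)}f(S^ix)g(T^ix)$, with a constant that depends only on $d,s,p_1,p_2$.
\end{corollary}

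Within the class of solvable groups the hypothesis of Theorem~\ref{thm:main} is optimal up to finite index.

\begin{corollary}\label{cor:solv}
A finitely generated solvable group is virtually nilpotent if and only if \eqref{eq:dkst} holds, with a single constant, for all of its measure-preserving actions and all pairs $S,T$ of its elements.
\end{corollary}

Two natural questions are not answered here. We do not prove the analogue of \eqref{eq:dkst} for three or more transformations, and we do not know whether \eqref{eq:main} holds for all $1<p_1,p_2<\infty$ with $p>1$. It does fail for $p_1=\infty$; see the end of Section~\ref{sec:erg}.

Theorem~\ref{thm:main} is transferred from a single example. Let $\Gamma$ be the free nilpotent group of class $s$ on two generators $S,T$. We equip it with the counting measure and let $S,T$ act by left multiplication.

\begin{theorem}\label{thm:group}
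Estimate \eqref{eq:main} holds on $X=\Gamma$ for all finitely supported functions.
\end{theorem}

The argument in \cite{dkst} relies on the fact that $i\mapsto S^{-i}T^i$ is a third one-parameter group. In $\Gamma$ it is only a polynomial sequence, and we proceed differently. The average \eqref{eq:av} is the inner product of two vectors, one read along an $S$-orbit and one along a $T$-orbit. We expand both in a common dictionary by least squares with a quadratic penalty $\lambda$, that is, by ridge regression~\cite{hk}. The average then becomes an integral over $\lambda$ of inner products of coefficient vectors. As long as the dictionary only grows when the scale decreases, each coefficient vector has bounded quadratic variation along its own orbit. This gives the desired estimate for every fixed $\lambda$. To integrate in $\lambda$ we need a power gain, which comes from the expansion of the graph of intersecting $S$- and $T$-orbits through a maximal inequality, Lemma~\ref{lem:max}.

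The use of non-polynomial spectral functions of Gram matrices as energies is inspired by \cite{oa1,oa2}, and resolvents also appear in \cite{llww}. The dictionary is selected greedily, as in the weak regularity lemma of Frieze and Kannan~\cite{fk}. The comparison of ergodic averages with dyadic ones goes back to Jones, Kaufman, Rosenblatt, and Wierdl~\cite{jkrw}.

In Section~\ref{sec:red} we deduce Theorem~\ref{thm:group} from Propositions~\ref{prop:fac} and~\ref{prop:gain}, which are proved in Sections~\ref{sec:fac} and~\ref{sec:gain}. Section~\ref{sec:erg} contains the proofs of Theorem~\ref{thm:main} and its corollaries. The one arithmetic fact that we need is proved in the Appendix.

\section{Averages on $\Gamma$, long and short variations}\label{sec:red}
The notation $A\lesssim B$ stands for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may depend on $s$ and on Lebesgue exponents, but on nothing else. We write $\|\cdot\|_q$ for the norm of $\ell^q(\Gamma)$ and $|E|$ for the cardinality of a set $E$. The norm and the inner product of the real Hilbert space $\ell^2$ are denoted by $|\cdot|$ and $\langle\cdot,\cdot\rangle$.

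Let $\dist(x,y)$ be the word length of $xy^{-1}$ and let $B(x,R)$ be the corresponding closed balls. By the theorem of Bass and Guivarc'h (see \cite{dk}),
\begin{equation}\label{eq:vol}
|B(x,R)|\sim R^D\quad\text{for }R\ge1,\qquad D=\sum_{i=1}^s i\cdot\operatorname{rank}(\Gamma_i/\Gamma_{i+1}),
\end{equation}
where $\Gamma=\Gamma_1\supset\Gamma_2\supset\cdots$ is the lower central series. In particular, the Hardy--Littlewood maximal operator $\Mx$ on $\Gamma$ is of weak type $(1,1)$ and is bounded on $\ell^q$ for $q>1$.

The \emph{height} is the homomorphism $h\colon\Gamma\to\Z$ with $h(S)=h(T)=1$. For $k\ge0$ let $I_k(x)\subset\Z$ be the dyadic interval of length $2^k$ that contains $h(x)$. The set $\{S^{t-h(x)}x:t\in I_k(x)\}$ is the \emph{$S$-segment of scale $k$} through $x$. As $k$ varies, these segments form nested partitions of $\Gamma$. We let $\E^S_k$ be the operator of averaging over them and put $\Mx^S\phi:=\sup_k\E^S_k|\phi|$. Doob's inequalities apply to $\Mx^S$. We define $T$-segments and $\E^T_k$ in the same way.

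Fix real functions $F,G$ on $\Gamma$ and finite sets $E_1,E_2$ such that
\begin{equation}\label{eq:restr}
|F|\le\one_{E_1},\qquad|G|\le\one_{E_2},\qquad\text{and set}\quad\mm:=|E_1|+|E_2|.
\end{equation}
Put $F_x(t):=F(S^{t-h(x)}x)$ and $G_x(t):=G(T^{t-h(x)}x)$ for $t\in\Z$. The sequence $F_x$ depends only on the $S$-orbit of $x$, and $G_x$ only on its $T$-orbit. For a finite interval $J\subset\Z$ write $\langle v,v'\rangle_J:=|J|^{-1}\sum_{t\in J}v(t)v'(t)$, with the norm $\|\cdot\|_J$. Thus
\[ M_n(F,G)(x)=\langle F_x,G_x\rangle_{[h(x),h(x)+n)}. \]

Fix also a largest scale $N$ and integers $0\le k_0<k_1<\cdots\le N$. An \emph{array} is a collection $a=(a_{k,l,r})$ of real or $\ell^2$-valued functions on $\Gamma$, indexed by $0\le l\le k\le N$ and $0\le r<2^l$. We abbreviate $a_k:=a_{k,0,0}$ and put $a_{N+1}:=0$. Its long variation and its short variations are
\[ \Sq_0a:=\Big(\sum_j|a_{k_j}-a_{k_{j-1}}|^2\Big)^{1/2},\qquad
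\Sq_la:=\Big(\sum_{k=l}^N2^{-l}\sum_r|a_{k,l,r}-a_k|^2\Big)^{1/2}\quad(l\ge1). \]
Let $I_{k,l,r}(x)$ be the $r$-th dyadic subinterval of $I_k(x)$ of length $2^{k-l}$. The array of interest is that of the dyadic averages
\[ A_{k,l,r}(x):=\langle F_x,G_x\rangle_{I_{k,l,r}(x)}. \]
Finally, we say that $Y\colon\Gamma\to\ell^2$ is \emph{$\eta$-spread at scale $k$} if
\[ \sum_{y\in B(x,2^k)}\langle Y(y),e\rangle^2\le\eta\,2^{kD} \]
for every $x\in\Gamma$ and every unit vector $e$.

\begin{proposition}\label{prop:fac}
There are random $\ell^2$-valued arrays $U=U^\lambda$ and $V=V^\lambda$, defined on a finite probability space and continuous in $\lambda>0$, with the following properties. For each $x$ and $k$, with probability at least $7/8$,
\begin{equation}\label{eq:fac}
A_{k,l,r}(x)=\int_0^\infty a^\lambda_{k,l,r}(x)\,\frac{d\lambda}\lambda\quad\text{for all }l,r,\qquad\text{where }a^\lambda_{k,l,r}:=\langle U^\lambda_{k,l,r},V^\lambda_{k,l,r}\rangle.
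\end{equation}
Moreover, every realization of $U$ satisfies \textup{(i)--(v)} below, and so does $V$ with $T,E_2$ in place of $S,E_1$.
\begin{enumerate}
\item[(i)] $U_{k,l,r}$ is constant on $S$-segments of scale $k$, and $|U_{k,l,r}|^2\le\min\{1,2^l\,\E^S_k\one_{E_1}\}$.
\item[(ii)] $\|\Sq_lU\|_q\lesssim(1+l)^{1/2}|E_1|^{1/q}$ for $l\ge0$ and $2\le q<\infty$.
\item[(iii)] For every $\beta>0$ there are sets $H_0,\dots,H_N$, each $H_k$ a union of $S$-segments of scale $k$, such that $\sum_k|H_k|\le\beta^{-2}|E_1|$ and
\[ |U_k(x)-U_{k'}(x)|\le2\beta\quad\text{whenever }k\le k'\le N+1\text{ and }x\notin\textstyle\bigcup_{k\le i<k'}H_i. \]
\item[(iv)] If $\lambda\le1$, then $U_{k,l,r}$ is $C2^l\lambda^{1/4}$-spread at scale $k$.
\item[(v)] $\big\|\sup_{k,l,r}|U_{k,l,r}|\big\|_2^2\lesssim\lambda^{-1}\mm$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:gain}
There is $c=c(s)>0$ such that $\|\Sq_la^\lambda\|_2\lesssim2^l\lambda^c\,\mm^{1/2}$ for every realization, all $0<\lambda\le1$, and all $l\ge0$.
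\end{proposition}

We assume these propositions for the rest of the section.

\subsection{Long and short variations of the dyadic averages}

\begin{lemma}\label{lem:dyadic}
Let $2<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2$. There is $\varepsilon>0$ such that for all $l\ge0$
\[ \|\Sq_lA\|_p\lesssim2^{l(1/2-\varepsilon)}|E_1|^{1/p_1}|E_2|^{1/p_2}. \]
\end{lemma}

\begin{proof}
Each difference appearing in $\Sq_lA(x)$ is deterministic and involves at most two scales. With probability at least $3/4$ it equals the integral of the corresponding difference of $a^\lambda(x)$. Hence Minkowski's inequality gives
\begin{equation}\label{eq:mink}
\|\Sq_lA\|_p\le\frac43\,\mathbf E\int_0^\infty\|\Sq_la^\lambda\|_p\,\frac{d\lambda}\lambda,
\end{equation}
where $\mathbf E$ is the expectation. Put $U_l^*:=\sup_{k,r}|U_{k,l,r}|$ and define $V_l^*$ likewise. The product rule yields
\begin{equation}\label{eq:prod}
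\Sq_la^\lambda\le V_l^*\,\Sq_lU+U_0^*\,\Sq_lV.
\end{equation}
By (i) and Doob's weak type inequality, $V_l^*\le1$ and $|\{V_l^*>t\}|\le2^lt^{-2}|E_2|$. Therefore $\|V_l^*\|_q\lesssim(2^l|E_2|)^{1/q}$ for $q>2$, and similarly for $U$. Together with (ii) and H\"older's inequality, this shows that
\begin{equation}\label{eq:nogain}
\|\Sq_la^\lambda\|_q\lesssim(1+l)^{1/2}2^{l/q_2}|E_1|^{1/q_1}|E_2|^{1/q_2}
\end{equation}
whenever $2<q_1,q_2<\infty$ and $1/q=1/q_1+1/q_2$. We also have, for some $c>0$,
\begin{equation}\label{eq:withgain}
\|\Sq_la^\lambda\|_2\lesssim2^l\min\{\lambda,\lambda^{-1}\}^c\max\{|E_1|,|E_2|\}^{1/2}.
\end{equation}
For $\lambda\le1$ this is Proposition~\ref{prop:gain}. For $\lambda>1$ it follows from \eqref{eq:prod} and from (ii) with $q=4$, since (i) and (v) give $\|U_0^*\|_4+\|V_l^*\|_4\lesssim(\mm/\lambda)^{1/4}$.

Let $\vartheta>0$ be small. Define $q_1,q_2$ by $1/p_i=(1-\vartheta)/q_i+\vartheta/2$ for an index $i$ with the larger $|E_i|$, and by $1/p_i=(1-\vartheta)/q_i$ for the other index. We fix $\vartheta$ so that $2<q_1,q_2<\infty$ in both cases and $1/p_2+\vartheta<1/2$. By log-convexity of the norms, \eqref{eq:nogain} and \eqref{eq:withgain} imply
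\[ \|\Sq_la^\lambda\|_p\lesssim(1+l)^{1/2}2^{l(1/p_2+\vartheta)}\min\{\lambda,\lambda^{-1}\}^{c\vartheta}|E_1|^{1/p_1}|E_2|^{1/p_2}. \]
It remains to insert this into \eqref{eq:mink}.
\end{proof}

\subsection{Deriving Theorem~\ref{thm:group}}
We first treat functions satisfying \eqref{eq:restr}. Define $k(n)$ by $2^{k(n)-3}\le n<2^{k(n)-2}$, put $N:=k(n_m)$, and let $k_0<k_1<\cdots$ be the distinct values of $k(n_j)$. Shift the dyadic grid by an integer $u$ chosen uniformly from $[0,2^N)$. Lemma~\ref{lem:dyadic} holds for each shifted grid, because right multiplication by $S^u$ commutes with the action and adds $u$ to the height.

Fix $x$ and $u$. For $1\le l\le k$ let $\Pi_{k,l}$ be the difference between the dyadic conditional expectations of the sequence $F_xG_x$ at the lengths $2^{k-l}$ and $2^{k-l+1}$, multiplied by $\one_{I_k(x)}$. Put $\Pi_{k,l}:=0$ for $l>k$. Define
\[ \widetilde M_n:=A_{k(n)}(x)+\sum_{l\ge1}e_{n,l},\qquad e_{n,l}:=\frac1n\sum_{t=h(x)}^{h(x)+n-1}\Pi_{k(n),l}(t). \]
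Then $\widetilde M_n=M_n(F,G)(x)$ as soon as $[h(x),h(x)+n)\subset I_{k(n)}(x)$, which happens for at least three quarters of the shifts. Consequently, $|M_{n_j}(F,G)(x)-M_{n_{j-1}}(F,G)(x)|$ is at most twice the mean of $|\widetilde M_{n_j}-\widetilde M_{n_{j-1}}|$ over $u$.

Write $\sigma_{k,l}^2:=2^{-l}\sum_r|A_{k,l,r}(x)-A_k(x)|^2$. By orthogonality $\sum_t\Pi_{k,l}(t)^2\le2^k\sigma_{k,l}^2$. Since $\Pi_{k,l}$ has sum zero on every dyadic interval of length $2^{k-l+1}$, any interval $J$ satisfies
\[ \Big|\sum_{t\in J}\Pi_{k,l}(t)\Big|^2\le2^{k-l+2}\sum_{t\in J}\Pi_{k,l}(t)^2. \]
On the block $\{n:k(n)=k\}$ the factor $1/n$ has supremum and total variation $O(2^{-k})$. So on this block both the supremum and the $2$-variation of $n\mapsto e_{n,l}$ are $O(2^{-l/2}\sigma_{k,l})$. We use the variation for the increments inside a block and the supremum for the at most two increments that enter or leave it. This gives
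\[ \Big(\sum_j|\widetilde M_{n_j}-\widetilde M_{n_{j-1}}|^2\Big)^{1/2}\lesssim\sum_{l\ge0}2^{-l/2}\Sq_lA(x). \]
By Minkowski's inequality and Lemma~\ref{lem:dyadic}, the left side of \eqref{eq:main} is $O(|E_1|^{1/p_1}|E_2|^{1/p_2})$.

The passage to general functions is the usual interpolation of restricted type estimates. Given functions $\epsilon_j$ with $\sum_j|\epsilon_j|^2\le1$, consider the trilinear form
\[ \Lambda(\phi_1,\phi_2,\phi_3):=\sum_x\sum_j\big(M_{n_j}(\phi_1,\phi_2)-M_{n_{j-1}}(\phi_1,\phi_2)\big)(x)\,\epsilon_j(x)\phi_3(x), \]
and let $p_3$ be the exponent dual to $p$. For finitely supported $\phi_\nu$, order the points by decreasing $|\phi_\nu|$ and let $\phi_{\nu,i}$ be the restriction of $\phi_\nu$ to the points with ranks in $[2^i,2^{i+1})$. The numbers $\alpha_{\nu,i}:=2^{i/p_\nu}\|\phi_{\nu,i}\|_\infty$ satisfy $\sum_i\alpha_{\nu,i}^{p_\nu}\lesssim\|\phi_\nu\|_{p_\nu}^{p_\nu}$. Our range of exponents is open. We may thus slightly increase the reciprocal exponent attached to the smallest of three indices $i_1,i_2,i_3$ and decrease the one attached to the largest. After splitting into real and imaginary parts we get, for some $\varepsilon>0$,
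\[ |\Lambda(\phi_{1,i_1},\phi_{2,i_2},\phi_{3,i_3})|\lesssim2^{-\varepsilon(\max i_\nu-\min i_\nu)}\alpha_{1,i_1}\alpha_{2,i_2}\alpha_{3,i_3}. \]
We sum by H\"older's inequality with the differences of the indices fixed, and then over these differences. This gives $|\Lambda|\lesssim\prod_\nu\|\phi_\nu\|_{p_\nu}$, and Theorem~\ref{thm:group} follows by duality.

\section{Proof of Proposition~\ref{prop:fac}}\label{sec:fac}

\subsection{Regression}
A \emph{dictionary} is a countable indexed family $\Dic=(u_\iota)$ of real sequences on $\Z$ with $\sum_\iota\|u_\iota\|_\infty^2<\infty$. If $\Dic\subset\Dic'$, we regard $\ell^2(\Dic)$ as a subspace of $\ell^2(\Dic')$. For $\lambda>0$, a finite interval $J$, a sequence $v$, and $w\in\ell^2(\Dic)$ put
\[ \J_J(v;w):=\Big\|v-\lambda^{-1/2}\sum_\iota w_\iota u_\iota\Big\|_J^2+|w|^2. \]
Let $K(v)=K^\lambda_{J,\Dic}(v)$ be the minimum over $w$ and $W(v)=W^\lambda_{J,\Dic}(v)$ the minimizer. If $\mathcal R$ is the operator $w\mapsto\sum w_\iota u_\iota$ into the space with the norm $\|\cdot\|_J$, then
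\[ W(v)=\lambda^{1/2}\mathcal R^*(\mathcal R\mathcal R^*+\lambda)^{-1}v,\qquad K(v)=\lambda\langle(\mathcal R\mathcal R^*+\lambda)^{-1}v,v\rangle_J. \]
So $W$ is linear, and $K$ is a non-negative quadratic form that increases with $\lambda$ and decreases with $\Dic$. We have
\begin{gather}
|W(v)|^2\le K(v)\le\|v\|_J^2,\qquad|W(v)|^2\le\lambda^{-1}\|v\|_J^2\sum_\iota\|u_\iota\|_\infty^2,\label{eq:basic}\\
\J_J(v;w)\ge K(v)+|w-W(v)|^2\qquad\text{for }w\in\ell^2(\Dic).\label{eq:convex}
\end{gather}
If $K^\lambda(v)\to0$ as $\lambda\to0$, then $v$ is orthogonal to the kernel of $\mathcal R\mathcal R^*$. Since $\int_0^\infty\rho(\rho+\lambda)^{-2}d\lambda=1$ for each eigenvalue $\rho>0$, we then have, for every $v'$,
\begin{equation}\label{eq:repro}
\langle v,v'\rangle_J=\int_0^\infty\langle W^\lambda(v),W^\lambda(v')\rangle\,\frac{d\lambda}\lambda.
\end{equation}

Suppose that an interval $I$ is partitioned into intervals $J$, each carrying a dictionary $\Dic_J\supset\Dic$. For a fixed $w\in\ell^2(\Dic)$ the number $\J_I(v;w)$ is the weighted mean of the numbers $\J_J(v;w)$. Taking $w=W_{I,\Dic}(v)$ in \eqref{eq:convex} we obtain
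\begin{equation}\label{eq:key}
\sum_J\frac{|J|}{|I|}\Big(K_{J,\Dic_J}(v)+|W_{J,\Dic_J}(v)-W_{I,\Dic}(v)|^2\Big)\le K_{I,\Dic}(v).
\end{equation}

\subsection{Clusters}
In order to use \eqref{eq:repro}, the two segments through a point must share a dictionary. We arrange this by carving out balls of a random radius, as in \cite{ckr}. We regard $S$-segments and $T$-segments as distinct objects, also at scale $0$. To a segment $\ell$ through $x$ we attach the sequence $v_\ell:=F_x$ or $v_\ell:=G_x$, according to its kind.

Let $L$ be a large integer. For each $k\le N$ take a maximal $L2^k$-separated set $z_1,z_2,\dots$ in $\Gamma$ and choose an integer radius uniformly from $[L2^k,2L2^k)$. Label each segment of scale $k$ by the least $i$ such that its lowest point lies within this radius of $z_i$. A \emph{cluster} of scale $k$ is the set of all segments of scale $k$, of both kinds, with a given label and a given interval of heights.

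The lowest points of the two segments through $x$ are at distance at most $2^{k+1}$. If their labels differ, then one of the balls contains exactly one of these points. For a given center this has probability at most $2/L$. By \eqref{eq:vol}, the number of centers within distance $4L2^k$ of $x$ is bounded independently of $L$. We can therefore fix $L$ so that the two segments belong to the same cluster with probability at least $7/8$.

From now on we fix a realization. A cluster of scale $k$ lies in a ball of radius $3L2^k$, so it consists of at most $b_k:=C2^{k(D-1)}$ segments. Each ball of radius $2^k$ meets $O(1)$ such clusters.

\subsection{Choice of the dictionaries}
We assign a dictionary to each cluster, going from scale $N$ down to scale $0$. A cluster $\mathcal C$ of scale $k$ over the interval $I$ starts with the union of the dictionaries of those clusters of scale $k+1$ that contain the parent of one of its segments. For $k=N$ it starts with the empty dictionary. Then, successively for $\lambda=1,\frac12,\frac14,\dots$, we repeat the following step for as long as possible. If there is a unit vector $(\theta_\ell)_{\ell\in\mathcal C}$ such that
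\[ u:=b_k^{-1/2}\sum_{\ell\in\mathcal C}\theta_\ell v_\ell\qquad\text{satisfies}\qquad K^\lambda_I(u)>\lambda^{1/4} \]
for the current dictionary, we add $\lambda^{1/2}u$ to the dictionary under a new index. We call $k$ the scale and $\lambda$ the level of this element. Note that $\|u\|_\infty\le1$.

Write $K(\cdot,\cdot)$ for the bilinear form of $K=K^\lambda_I$ before the step. The step replaces $K(v)$ by
\[ \min_{t\in\mathbb R}\big(K(v-tu)+t^2\big)=K(v)-\frac{K(u,v)^2}{1+K(u)}. \]
By the Cauchy--Schwarz inequality $\sum_\ell K(u,v_\ell)^2\ge b_kK(u)^2$. Thus $2^k\sum_{\ell\in\mathcal C}K(v_\ell)$ drops by at least $2^{k-1}b_k\lambda^{1/2}$. Now consider the sum of $2^kK^\lambda(v_\ell)$ over all segments of the current scale $k$. Initially it is at most $\mm$. It does not increase when an element of any level is added, nor, by \eqref{eq:key}, when we pass to the next scale. Therefore the scales $k(\iota)$ of the elements of level $\lambda$ satisfy $\sum2^{k(\iota)D}\lesssim\lambda^{-1/2}\mm$. In particular, each level has finitely many steps. Multiplying by $\lambda$ and summing over the levels, we get
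\begin{equation}\label{eq:trace}
\sum_\iota2^{k(\iota)D}\|u_\iota\|_\infty^2\lesssim\mm,
\end{equation}
so all the families constructed are indeed dictionaries.

Let $\Dic$ be the final dictionary of $\mathcal C$ and let $J\subset I$ have length $2^{k-l}$. From $\J_J\le2^l\J_I$ and the monotonicity in $\lambda$ we conclude that
\begin{equation}\label{eq:small}
K^\lambda_{J,\Dic}\Big(\sum_{\ell\in\mathcal C}\theta_\ell v_\ell\Big)\le2^l(2\lambda)^{1/4}b_k\sum_\ell\theta_\ell^2\qquad\text{for all }0<\lambda\le1\text{ and all real }\theta_\ell.
\end{equation}

\subsection{Verification of the properties}
Define
\[ U^\lambda_{k,l,r}(x):=W^\lambda_{I_{k,l,r}(x),\Dic}(F_x),\qquad\kappa_k(x):=K^\lambda_{I_k(x),\Dic}(F_x), \]
where $\Dic$ is the dictionary of the cluster that contains the $S$-segment of scale $k$ through $x$. Define $V^\lambda$ in the same way from $G_x$ and the $T$-segments. All these vectors lie in the $\ell^2$ space over the set of all indices. When the two segments through $x$ lie in the same cluster, \eqref{eq:fac} follows from \eqref{eq:repro}, which applies by \eqref{eq:small}. It is enough to check (i)--(v) for $U$. Property (i) is immediate from \eqref{eq:basic}.

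\emph{Property} (ii). Suppose that $\xi_1,\xi_2,\ldots\ge0$ are constant on $S$-segments of respective scales $j_1<j_2<\cdots$, and that $\E^S_{j_i}\sum_{i'\le i}\xi_{i'}\le B$ for all $i$. For any positive integer $n$, summing repeatedly over the smallest index gives the familiar bound
\begin{equation}\label{eq:moment}
\sum_x\Big(\sum_i\xi_i\Big)^n\le n!\sum_x\sum_{i_1\ge\cdots\ge i_n}\xi_{i_1}\cdots\xi_{i_n}\le n!\,B^{n-1}\sum_x\sum_i\xi_i.
\end{equation}
Note that $0\le\kappa_k\le1$ and $\sum_x\kappa_k\le|E_1|$. For $l=0$ take $\xi_j=|U_{k_j}-U_{k_{j-1}}|^2\le4$, which is constant on segments of scale $k_{j-1}$. By \eqref{eq:key}, $\E^S_{k_j}\xi_j\le\kappa_{k_j}-\E^S_{k_j}\kappa_{k_{j-1}}$. Telescoping shows that $B=5$ is admissible and that $\sum_x\sum_j\xi_j\le|E_1|$.

For $l\ge1$ take $\xi_k=2^{-l}\sum_r|U_{k,l,r}-U_k|^2$, which is constant on segments of scale $k$. We apply \eqref{eq:key} with $\Dic_J=\Dic$ and use that $K$ decreases with the dictionary, to get $\xi_k\le\kappa_k-\E^S_k\kappa_{k-l}$. Now telescoping gives $B=l$ and $\sum_x\sum_k\xi_k\le l|E_1|$. In both cases \eqref{eq:moment} proves (ii) for $q=2n$, and H\"older's inequality gives the intermediate exponents.

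\emph{Property} (iii). Put $\overline U_{N+1}:=0$. For $k=N,\dots,0$ let $H_k:=\{|U_k-\overline U_{k+1}|>\beta\}$, and let $\overline U_k$ equal $U_k$ on $H_k$ and $\overline U_{k+1}$ elsewhere. Then $|U_k-\overline U_k|\le\beta$, which gives the displayed inequality in (iii). The vector $\overline U_{k+1}$ is constant on segments of scale $k+1$ and is supported on the corresponding dictionary. By \eqref{eq:convex},
\[ \beta^2|H_k|+\sum_x\J_{I_k(x)}(F_x;\overline U_k(x))\le\sum_x\J_{I_k(x)}(F_x;\overline U_{k+1}(x))=\sum_x\J_{I_{k+1}(x)}(F_x;\overline U_{k+1}(x)). \]
For $k=N$ the right side equals $\|F\|_2^2\le|E_1|$. Summing in $k$ gives $\beta^2\sum_k|H_k|\le|E_1|$.

\emph{Property} (iv). By \eqref{eq:basic} and \eqref{eq:small}, the map $(\theta_\ell)\mapsto\sum_\ell\theta_\ell W_{J,\Dic}(v_\ell)$ has squared norm at most $2^l(2\lambda)^{1/4}b_k$. The same holds for its adjoint, so $\sum_{\ell\in\mathcal C}\langle W_{J,\Dic}(v_\ell),e\rangle^2\le2^l(2\lambda)^{1/4}b_k$ for unit vectors $e$. Multiply by $2^k$, the cardinality of a segment, and sum over the $O(1)$ clusters that meet $B(x,2^k)$.

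\emph{Property} (v). An element $u_\iota$ is inherited along chains of clusters of decreasing consecutive scales, in which neighbors have a point in common. Their diameters sum to $O(2^{k(\iota)})$. Hence all the clusters that use $u_\iota$ lie in one ball $B_\iota$ of radius $O(2^{k(\iota)})$. By \eqref{eq:basic}, $|U_{k,l,r}|^2\le\lambda^{-1}\sum_\iota\|u_\iota\|_\infty^2\one_{B_\iota}$, and (v) follows from \eqref{eq:trace}. \qed

\section{Proof of Proposition~\ref{prop:gain}}\label{sec:gain}
For $Z\colon\Gamma\to\ell^2$ define
\[ \omega^S_k(Z):=\sup_{|e|=1}\E^S_k\langle Z,e\rangle^2, \]
and define $\omega^T_k$ analogously. The function $\omega^S_k(Z)$ is constant on $S$-segments of scale $k$. If $Y$ is also constant on them, then
\begin{equation}\label{eq:omega}
\E^S_k\langle Y,Z\rangle^2\le|Y|^2\,\omega^S_k(Z).
\end{equation}
We have to show that the vectors $V_k$ met along an $S$-segment rarely point in a common direction. We do this first at one scale and then at all scales together. Both lemmas remain true when the roles of $S$ and $T$ are exchanged.

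\begin{lemma}\label{lem:single}
There is $\delta=\delta(s)\in(0,1]$ with the following property. If $Z$ is square summable, constant on $T$-segments of scale $k$, $\eta$-spread at scale $k$, and $|Z|\le2$, then
\[ \|\omega^S_k(Z)\|_2^2\lesssim\eta^\delta\|Z\|_2^2. \]
\end{lemma}

\begin{proof}
Consider $\Phi:=Z\otimes Z$ as a function with values in the Hilbert--Schmidt operators. Then $\omega^S_k(Z)\le|\E^S_k\Phi|$ and $\E^T_k\Phi=\Phi$. Let $n$ be the integer from Lemma~\ref{lem:walk} in the Appendix. The operator $\mathcal P:=\E^T_k\E^S_k\E^T_k$ is positive semidefinite, so the spectral theorem and H\"older's inequality give
\[ \|\E^S_k\Phi\|_2^2=\langle\mathcal P\Phi,\Phi\rangle\le\langle\mathcal P^n\Phi,\Phi\rangle^{1/n}\|\Phi\|_2^{2-2/n}. \]
The kernel of $\E^S_k$ is at most three times that of left convolution with the uniform probability measure on $\{S^i:|i|\le2^k\}$, and similarly for $T$. By Lemma~\ref{lem:walk}, the kernel of $(\E^T_k\E^S_k)^n$ is $O(2^{-kD})$. It vanishes when $\dist(x,y)>n2^{k+1}$. Since $\mathcal P^n\Phi=(\E^T_k\E^S_k)^n\Phi$, we obtain
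\[ \langle\mathcal P^n\Phi,\Phi\rangle\lesssim2^{-kD}\sum_x\sum_{y\in B(x,n2^{k+1})}\langle Z(x),Z(y)\rangle^2\lesssim\eta\|Z\|_2^2, \]
where we covered the ball by $O(1)$ balls of radius $2^k$. As $\|\Phi\|_2^2\le4\|Z\|_2^2$, the lemma holds with $\delta=1/n$.
\end{proof}

Fix $\lambda\le1$ and put
\[ \eta:=\lambda^{1/4},\qquad\theta:=\tfrac12\eta^{\delta/(1+\delta)},\qquad\beta:=\theta^{\delta/16}. \]
Note that $\eta\lesssim\beta^2\le1$.

\begin{lemma}\label{lem:max}
There is a constant $C_0$ such that $\big|\{\sup_k\omega^S_k(V_k)>C_0\beta^2\}\big|\lesssim\beta^2\mm$.
\end{lemma}

The idea is to divide the scales into periods during which only a proportion $\theta$ of the vectors move appreciably. The number of periods is proportional to $\theta^{-1}$. By Lemma~\ref{lem:single}, each of them costs a power of $\theta$ higher than the first.

\begin{proof}
By \eqref{eq:vol} and Christ's construction~\cite{christ}, there are nested partitions of $\Gamma$ into \emph{cubes} of scales $0\le k\le N$, such that a cube $Q$ of scale $k_Q$ has diameter $O(2^{k_Q})$ and $|Q|\sim2^{k_QD}$. Cubes of different scales are regarded as distinct. Let $\widetilde Q$ be the set of points within distance $2^{k_Q}$ of $Q$. Let $H_k$ be the sets given by (iii) for $V$ and $\beta$.

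\emph{Step 1. Stopping cubes.} All cubes of scale $N$ are declared principal. For a principal cube $P$ put $H(P,k):=\bigcup_{k\le i<k_P}H_i$. Let $\operatorname{Stop}(P)$ be the family of maximal descendants $Q$ of $P$ such that
\[ |H(P,k_Q)\cap\widetilde Q|>\theta\,2^{k_QD}. \]
These cubes are declared principal in their turn. Let $\mathcal T(P)$ consist of $P$ and those of its descendants that neither belong to $\operatorname{Stop}(P)$ nor descend from a member of it. The families $\mathcal T(P)$ partition the set of all cubes.

Let $H_P$ be the union of the sets $H(P,k_Q)\cap\widetilde Q$ over $Q\in\operatorname{Stop}(P)$. These cubes are disjoint and $\Mx\one_{H_P}\gtrsim\theta$ on them, so their total cardinality is $O(\theta^{-1}|H_P|)$. The set $H_P$ is covered by the sets $H_{k_{Q'}}\cap\widetilde{Q'}$, where $Q'$ runs over the cubes whose parent lies in $\mathcal T(P)$. At each scale the sets $\widetilde{Q'}$ have bounded overlap. Hence
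\begin{equation}\label{eq:count}
\sum_P\sum_{Q\in\operatorname{Stop}(P)}|Q|\lesssim\theta^{-1}\sum_k|H_k|\le\theta^{-1}\beta^{-2}\mm.
\end{equation}

\emph{Step 2. A majorant.} Let $Q\in\operatorname{Stop}(P)$ and $i:=k_Q+1$. Let $Q^T$ be the union of the $T$-segments of scale $i$ that meet $Q$, and define
\[ \phi_Q:=2\,\omega^S_i(\one_{Q^T}V_i)+\omega^S_i(\one_{Q^T\cap H(P,i)}),\qquad\Psi_P:=\sum_{Q\in\operatorname{Stop}(P)}\phi_Q, \]
where scalars are regarded as one-dimensional vectors. Both arguments of $\omega^S_i$ are constant on $T$-segments of scale $i$. The first is $C\eta$-spread by (iv). The parent of $Q$ does not satisfy the stopping condition, so $|Q^T\cap H(P,i)|\le\theta2^{iD}$. In particular, the second argument is $\theta$-spread. Lemma~\ref{lem:single} gives
\begin{equation}\label{eq:phi}
\|\phi_Q\|_2^2\lesssim(\eta^\delta+\theta^{1+\delta})|Q|\lesssim\theta^{1+\delta}|Q|.
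\end{equation}

Now let $Q'\in\mathcal T(P)$ have scale $k$, let $y\in Q'$, and let $e$ be a unit vector. Suppose first that $y$ lies in no cube of $\operatorname{Stop}(P)$. Then the cube of scale $0$ containing $y$ belongs to $\mathcal T(P)$. As $\theta<1$, this forces $y\notin H(P,0)$. By (iii), and by (iv) at scale $0$, we get $|V_k(y)|\le2\beta+|V_0(y)|\lesssim\beta$. Suppose next that $y\in Q\in\operatorname{Stop}(P)$. Then $i=k_Q+1\le k$, and (i) and (iii) give
\[ \langle V_k(y),e\rangle^2\le8\beta^2+2\langle V_i(y),e\rangle^2+\one_{H(P,i)}(y). \]
Since $\E^S_k=\E^S_k\E^S_i$, the two cases together show that
\[ \E^S_k\big(\one_{Q'}\langle V_k,e\rangle^2\big)\le C\beta^2+\E^S_k\Psi_P. \]
A segment of scale $k$ meets $O(1)$ cubes of that scale. Therefore
\begin{equation}\label{eq:dom}
\sup_k\omega^S_k(V_k)\lesssim\beta^2+\sup_P\Mx^S\Psi_P.
\end{equation}

\emph{Step 3. Summation.} Let $q:=(2+\delta)/(1+\delta)\in(1,2)$ and let $q'$ be the dual exponent. The function $\phi_Q$ is supported within distance $O(2^{k_Q})$ of $Q$. So for $\psi\ge0$, \eqref{eq:phi} gives
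\[ \sum_x\Psi_P\psi\lesssim\theta^{(1+\delta)/2}\sum_{Q\in\operatorname{Stop}(P)}|Q|\inf_Q(\Mx\psi^2)^{1/2}
\lesssim\theta^{(1+\delta)/2}\Big(\sum_{Q\in\operatorname{Stop}(P)}|Q|\Big)^{1/q}\|\psi\|_{q'}. \]
Here we used that the cubes are disjoint and that $q'>2$. By duality and \eqref{eq:count},
\[ \sum_P\|\Psi_P\|_q^q\lesssim\theta^{1+\delta/2}\,\theta^{-1}\beta^{-2}\mm=\beta^6\mm. \]
By Doob's inequality, the set $\{\sup_P\Mx^S\Psi_P>\beta^2\}$ has cardinality $O(\beta^{6-2q}\mm)=O(\beta^2\mm)$. In view of \eqref{eq:dom} this proves the lemma.
\end{proof}

We turn to the proof of the proposition and write $a=a^\lambda$. Let $\mathcal B_1$ be the set where $\omega^S_k(V_k)$ or $\omega^T_k(U_k)$ exceeds $C_0\beta^2$ for some $k$. By Lemma~\ref{lem:max}, $|\mathcal B_1|\lesssim\beta^2\mm$. Let $Y$ be constant on $S$-segments and $Z$ on $T$-segments of scale $k$. We sum \eqref{eq:omega} over the segments on which $\omega^S_k(V_k)\le C_0\beta^2$, and argue symmetrically for $T$, to get
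\begin{equation}\label{eq:good}
\sum_{x\notin\mathcal B_1}\big(\langle Y,V_k\rangle^2+\langle U_k,Z\rangle^2\big)\lesssim\beta^2\big(\|Y\|_2^2+\|Z\|_2^2\big).
\end{equation}

Next we bound $\sup_k|a_k|$. Put $\gamma:=\beta^{1/3}$, and let $H^U_k$ and $H^V_k$ be the sets from (iii) for $U$ and $V$ with $\gamma$ in place of $\beta$. Given $x$ and $k$, let $i\ge k$ be the least index with $x\in H^U_i\cup H^V_i$, or let $i=N+1$ if there is none. Then $|a_k(x)-a_i(x)|\le4\gamma$. So if $\sup_k|a_k(x)|>5\gamma$, then there is an $i$ with $x\in H^U_i\cup H^V_i$ and $|a_i(x)|>\gamma$. Apply \eqref{eq:good} at each scale $i$ with $Y=\one_{H^U_i}U_i$ and $Z=\one_{H^V_i}V_i$. By Chebyshev's inequality, there are $O(\gamma^{-2}\beta^2\gamma^{-2}\mm)$ such points outside $\mathcal B_1$. Consequently,
\[ \mathcal B:=\mathcal B_1\cup\{\sup\nolimits_k|a_k|>5\gamma\}\qquad\text{satisfies}\qquad|\mathcal B|\lesssim\gamma^2\mm. \]
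By \eqref{eq:prod}, (i), and (ii) with $q=4$,
\begin{equation}\label{eq:onbad}
\sum_{x\in\mathcal B}(\Sq_la)^2\le|\mathcal B|^{1/2}\|\Sq_lU+\Sq_lV\|_4^2\lesssim(1+l)\gamma\,\mm.
\end{equation}

It remains to estimate the sum outside $\mathcal B$. Every difference in $\Sq_la$ has the form
\[ \Delta=\langle U_k+Y,V_k+Z\rangle-\langle U_k,V_k\rangle=\Delta'+\langle Y,Z\rangle,\qquad\Delta':=\langle Y,V_k\rangle+\langle U_k,Z\rangle. \]
For $l=0$ we take $k=k_{j-1}$ and $Y=U_{k_j}-U_k$. For $l\ge1$ we take $Y=U_{k,l,r}-U_k$. In both cases $Z$ is the corresponding difference of $V$, and \eqref{eq:good} controls $\Delta'$.

If $l=0$, then $|\Delta|\le10\gamma$ outside $\mathcal B$. There $\Delta^2\le|\Delta||\Delta'|+10\gamma|Y||Z|$, and hence
\[ \Delta^2\le(\Delta')^2+20\gamma|Y||Z|. \]
If $l\ge1$, then $Z$ is $C2^l\eta$-spread at scale $k$ by (iv). From \eqref{eq:omega}, the bound $|Y|\le2$, and Lemma~\ref{lem:single} we get
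\[ \sum_x\langle Y,Z\rangle^2\le2\|Y\|_2\|\omega^S_k(Z)\|_2\lesssim(2^l\eta)^{\delta/2}\|Y\|_2\|Z\|_2. \]
In either case $\sum_{x\notin\mathcal B}\Delta^2\lesssim2^{l/2}(\gamma+\eta^{\delta/2})(\|Y\|_2^2+\|Z\|_2^2)$. We sum over all the differences, use (ii) with $q=2$, and add \eqref{eq:onbad}. The result is
\[ \|\Sq_la\|_2^2\lesssim(1+l)2^{l/2}(\gamma+\eta^{\delta/2})\,\mm. \]
Both $\gamma$ and $\eta$ are bounded by positive powers of $\lambda$, so the proposition follows. \qed

\section{Ergodic averages, deriving Theorem~\ref{thm:main} and the corollaries}\label{sec:erg}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Calder\'on's transference~\cite{cald}. Since $\Gamma$ is free nilpotent, the transformations $S,T$ define a measure-preserving action of $\Gamma$ on $X$. Let $R:=n_m$, and for $x\in X$ put
\[ F^x(y):=f(yx)\one_{B(1,2R)}(y),\qquad G^x(y):=g(yx)\one_{B(1,2R)}(y),\qquad y\in\Gamma. \]
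For $y\in B(1,R)$ and $n\le R$ we have $M_n(f,g)(yx)=M_n(F^x,G^x)(y)$. Denote the square function in \eqref{eq:main} by $\Sq(f,g)$. Invariance of $\mu$, Theorem~\ref{thm:group}, and H\"older's inequality give
\begin{align*}
|B(1,R)|\,\|\Sq(f,g)\|_{\Lp^p(X)}^p&\le\int_X\|\Sq(F^x,G^x)\|_p^p\,d\mu(x)\lesssim\int_X\|F^x\|_{p_1}^p\|G^x\|_{p_2}^p\,d\mu(x)\\
&\le|B(1,2R)|\,\|f\|_{\Lp^{p_1}(X)}^p\|g\|_{\Lp^{p_2}(X)}^p.
\end{align*}
By \eqref{eq:vol}, this proves the theorem.
\end{proof}

For commuting $S,T$ one can use the squares $[0,R)^2$ and $[0,2R)^2$ in $\Z^2$ instead of the balls, so invertibility is not needed in that case. Below we write $e(t):=e^{2\pi\mathrm it}$ and $\T:=\mathbb R/\Z$.

\begin{proof}[Proof of Corollary~\ref{cor:rho}]
Sufficiency follows from \eqref{eq:main}, by Minkowski's inequality if $p\le2$ and by the inclusion $\ell^2\subset\ell^p$ if $p\ge2$.

Necessity is already visible for single averages, so let $S=T$, $g=1$, and $n_j=4^j$. For the rotation of $\T$ by $4^{-j}$ we have $M_{n_j}(e,1)=0$ and $M_{n_{j-1}}(e,1)=c_je$ with $|c_j|\ge1/2$. Take the product of these rotations for $1\le j\le m$ and $f(x)=\sum_je(x_j)$. Each of the $m$ increments has a Fourier coefficient of modulus at least $1/2$, while $\|f\|_{\Lp^{p_1}}\lesssim m^{1/2}$ by Khintchine's inequality. This forces $\varrho\ge2$. Next take the disjoint union of the same rotations and $f=e$. Each increment again has norm at least $1/2$, while $\|f\|_{\Lp^{p_1}}\|g\|_{\Lp^{p_2}}=m^{1/p}$. This forces $\varrho\ge p$.
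\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phase}]
Let $X_0\cong\T^{d+1}$ be the group of polynomial maps $\varphi\colon\Z\to\T$ of degree at most $d$, with its Haar probability measure. Put
\[ S_0\varphi:=\varphi(\cdot+1),\qquad T_0\varphi:=\varphi(\cdot+1)+P-P(\cdot+1). \]
These maps preserve the measure. They belong to the group generated by the shift and the translations of $X_0$, which is nilpotent of class at most $d+1$. We have $T_0^i\varphi=\varphi(\cdot+i)+P-P(\cdot+i)$. So the functions $f_0(\varphi):=e(\varphi(0))$ and $g_0(\varphi):=e(P(0)-\varphi(0))$ satisfy $f_0(S_0^i\varphi)g_0(T_0^i\varphi)=e(P(i))$. Apply Theorem~\ref{thm:main} to $S\times S_0$, $T\times T_0$, $f\otimes f_0$, and $g\otimes g_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solv}]
Suppose that there is a normal nilpotent subgroup of finite index $q$. It contains $S^q$ and $T^q$. Let $M'_n$ be the averages for this pair, with $M'_0:=0$. Then
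\[ \Big\|M_n(f,g)-\frac1q\sum_{r=0}^{q-1}M'_{\lfloor n/q\rfloor}(f\circ S^r,g\circ T^r)\Big\|_{\Lp^2(X)}\le\frac{2q}n\|f\|_{\Lp^4(X)}\|g\|_{\Lp^4(X)}. \]
These errors are square summable in $n$, so \eqref{eq:dkst} follows from Theorem~\ref{thm:main}.

Conversely, a finitely generated solvable group that is not virtually nilpotent has exponential growth, by the Milnor--Wolf theorem (see \cite{dk}). Bergelson and Leibman~\cite{bl2} showed that every such group has a measure-preserving action on a probability space and two elements for which the averages \eqref{eq:av} of some bounded functions diverge in $\Lp^2$. This is incompatible with \eqref{eq:dkst}.
\end{proof}

Finally, we show that $p_1=\infty$ must be excluded. Let $S,T$ be the coordinate shifts of $\Z^2$. Let $f(i,i')=(-1)^j$ for $4^j\le i<4^{j+1}$, $j\ge0$, and $f=0$ elsewhere. Let $g$ be the indicator function of $\{0\}\times[0,2\cdot4^m)$. On $\{0\}\times[0,4^m)$ the averages $M_{4^j}(f,g)$, $1\le j\le m$, alternate in sign and have modulus at least $1/2$. Hence there is no bound on $\Lp^\infty\times\Lp^p$ for any finite variation exponent.

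\section{Appendix}
The following is a bound of Waring type. Much more precise statements about high convolution powers of polynomial curves are proved in \cite{imms,song} by the circle method. We only need an upper bound, which has a short proof.

\begin{lemma}\label{lem:walk}
For an integer $R\ge1$ let $\sigma$ be the law of $T^jS^i$, where $i,j$ are independent and uniform in $[-R,R]\cap\Z$. There is a positive integer $n=n(s)$ such that $\|\sigma^{*n}\|_\infty\lesssim R^{-D}$.
\end{lemma}

\begin{proof}
We use induction on $s$. For $s=1$ we have $\Gamma=\Z^2$ and can take $n=1$. Let $s\ge2$. The central subgroup $\Gamma_s$ is free abelian of some finite rank $r$. The quotient $\overline\Gamma:=\Gamma/\Gamma_s$ is free nilpotent of class $s-1$ and has growth degree $\overline D=D-sr$. By the induction hypothesis there is a fixed convolution power $\nu$ of $\sigma$ whose image $\overline\nu$ on $\overline\Gamma$ is $O(R^{-\overline D})$. This image is supported in a ball of radius $O(R)$.

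For a character $\chi$ of $\Gamma_s$, let $\pi_\chi$ be the representation of $\Gamma$ by left translations on the functions $\phi$ with $\phi(zx)=\chi(z)^{-1}\phi(x)$ for $z\in\Gamma_s$, normed by $\|\phi\|^2=\sum_{\overline\Gamma}|\phi|^2$. Then $\pi_\chi(z)=\chi(z)$. The function $\nu_\chi(x):=\sum_z\chi(z)\nu(zx)$ belongs to this space, and $|\nu_\chi|\le\overline\nu$. Plancherel's theorem on $\Gamma_s$ gives
\[ \|\nu^{*(2j+2)}\|_\infty\le\|\nu^{*(j+1)}\|_2^2=\int\|\pi_\chi(\nu)^j\nu_\chi\|^2\,d\chi\lesssim R^{-\overline D}\int\|\pi_\chi(\nu)\|^{2j}\,d\chi. \]
It suffices to find $j$ for which the last integral is $O(R^{-sr})$.

The group $\Gamma_s$ is generated by the commutators $z=ywy^{-1}w^{-1}$ with $y\in\{S,T\}$ and $w\in\Gamma_{s-1}$. Fix $r$ linearly independent such commutators $z_1,\dots,z_r$ and write $\chi(z_i)=e(\alpha_i)$. Under the Haar measure $d\chi$ the $\alpha_i$ are independent and uniform in $\T$. Let $\|\cdot\|_\T$ be the distance to the nearest integer, and put
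\[ B:=R^{s-1},\qquad\rho(\alpha):=R^{-1}\big|\{a\in\Z:|a|\le2R,\ \|a\alpha\|_\T\le1/B\}\big|. \]
We claim that
\begin{equation}\label{eq:claims}
\|\pi_\chi(\nu)\|^2\lesssim\rho(\alpha_i)\quad\text{for each }i,\qquad\text{and}\qquad\int_\T\rho(\alpha)^{s+2}\,d\alpha\lesssim R^{-s}.
\end{equation}
Given these estimates, we can take $j=r(s+2)$.

To prove the first one, write $z_i=ywy^{-1}w^{-1}$, $\alpha=\alpha_i$, and $\pi=\pi_\chi$. For unit vectors $\phi,\phi'$ the function $\Theta(x):=|\langle\pi(x)\phi,\phi'\rangle|^2$ is well defined on $\overline\Gamma$. By the Cauchy--Schwarz inequality and the bound on $\overline\nu$, the quantity $|\langle\pi(\nu)\phi,\phi'\rangle|^2$ is at most a constant times the mean of $\Theta$ over a ball of radius $O(R)$ in $\overline\Gamma$. The image of $w$ lies in the last term of the lower central series of $\overline\Gamma$, so $w^b$ has length $O(|b|^{1/(s-1)})$ there (see \cite{dk}). Thus $y^aw^b$ has length $O(R)$ for $|a|\le R$ and $|b|\le B$. After enlarging the ball by a constant factor we may replace $\Theta(x)$ by the mean of $\Theta(xy^aw^b)$ over these $a,b$. It is therefore enough to show that
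\begin{equation}\label{eq:heis}
\frac1{RB}\sum_{|a|\le R}\sum_{|b|\le B}|\langle\pi(y)^a\pi(w)^b\phi,\psi\rangle|^2\lesssim\rho(\alpha)
\end{equation}
for all unit vectors $\phi,\psi$.

Let $\mathsf P$ be the spectral measure of $\pi(w)$ on $\T$. The commutation relation gives $\pi(y)^a\mathsf P(J)=\mathsf P(J-a\alpha)\pi(y)^a$. For fixed $a$, the inner products in \eqref{eq:heis} are the Fourier coefficients of the complex measure $\tau_a(J):=\langle\pi(y)^a\mathsf P(J)\phi,\psi\rangle$. Its total variation satisfies $|\tau_a|(J)\le\|\mathsf P(J)\phi\|\,\|\mathsf P(J-a\alpha)\psi\|$. Partition $\T$ into $B$ arcs $J$ of equal length. Majorizing the cutoff in $b$ by the Fej\'er weights, we bound the left side of \eqref{eq:heis} by a constant times
\[ \frac1R\sum_{|a|\le R}\iint\frac{d|\tau_a|(t)\,d|\tau_a|(t')}{(1+B\|t-t'\|_\T)^2}\lesssim\sum_J\|\mathsf P(J)\phi\|^2\,\frac1R\sum_{|a|\le R}\|\mathsf P(J-a\alpha)\psi\|^2. \]
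For fixed $J$, a point of $\T$ lies in at most $R\rho(\alpha)$ of the arcs $J-a\alpha$. This proves \eqref{eq:heis}.

For the second estimate in \eqref{eq:claims} we use Vinogradov's classical argument. Suppose that $\rho(\alpha)\ge t\ge40/R$. Two of the integers counted by $\rho(\alpha)$ differ by some $q$ with $1\le q\le8/t$, and then $\zeta:=\|q\alpha\|_\T\le2/B$. One residue class modulo $q$ contains at least $tR/q$ of these integers. This class has at most $5R/q$ terms in $[-2R,2R]$, and along it $a\alpha$ moves in steps of length $\zeta$. If $\zeta>0$, it passes at most $2+5R\zeta/q$ times through the arc $[-1/B,1/B]$, and each pass takes at most $4/(B\zeta)$ terms. Hence
\[ \frac{tR}q\le\frac8{B\zeta}+\frac{20R}{qB}. \]
Since $t\ge40/B$, we conclude that $\zeta\lesssim t^{-2}R^{-s}$, which is also true if $\zeta=0$. Summing over $q$, we see that the set $\{\rho\ge t\}$ has measure $O(t^{-3}R^{-s})$. For $t<40/R$ its measure is trivially $O(t^{-s}R^{-s})$. As $\rho\le5$ and $s+2>\max\{3,s\}$, integration in $t$ completes the proof.
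\end{proof}

\end{document}
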